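\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[margin=1.1in]{geometry}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem{definition}[lemma]{Definition}
\numberwithin{equation}{section}

\def\Z{\mathbb Z}\def\Q{\mathbb Q}\def\C{\mathbb C}\def\F{\mathbb F}
\def\K{\mathbb K}\def\Aff{\mathbb A}\def\Gm{\mathbb G_m}
\def\Sp{\mathrm{Sp}}\def\Tr{\mathrm{Tr}}\def\End{\mathrm{End}}
\def\Cat{\mathrm{Cat}}\def\Ent{\mathrm{Ent}}
\def\Hil{\mathcal H}\def\SL{\mathscr L}\def\Sh{\mathcal S}
\def\X{\mathcal X}\def\J{\mathcal J}\def\G{\mathcal G}
\def\eps{\varepsilon}

\begin{document}

\title{\large\texttt{EIGENSHEAVES, ENTANGLEMENT AND PROOF OF PAGE'S LAW
FOR COUPLED QUANTUM CAT MAPS}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle
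\setcounter{section}{-1}

\begin{abstract}
The eigenstates of a chaotic system with two equal parts are conjectured
to be entangled like random vectors: the Schmidt spectrum should obey the
Marchenko--Pastur law, and the entropy should fall short of its maximum by
Page's constant $\frac12$. We prove this for the Hecke eigenstates of
quantum cat maps with any even number of degrees of freedom, as
$\hbar=1/p\to0$ along the primes. The map is fixed and satisfies an
explicit open condition, which holds for the nearest-neighbor chain. The
result applies to each eigenstate outside an explicit resonant set of
density zero. The main tool is the Gurevich--Hadani construction of
eigenstates from a non-rational realization of the Heisenberg
representation. It turns the moments of the Schmidt spectrum into a count
of walks on a tree.
\end{abstract}

\tableofcontents

\section{Introduction}

A quantum system made of two parts has a Hilbert space
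$\Hil=\Hil_X\otimes\Hil_Y$. A unit vector $\Psi\in\Hil$ can be read as a
matrix, and everything that can be observed in the part $X$ is recorded by
the reduced density matrix
\[
D_\Psi=\Psi\Psi^*\in\End(\Hil_X).
\]
Its eigenvalues form the \emph{Schmidt spectrum} of $\Psi$, and
$\Ent(\Psi)=-\Tr\,D_\Psi\log D_\Psi$ is the \emph{entanglement entropy}.
We want to compute these when $\Psi$ is an eigenstate of a chaotic system.

\subsection{Entanglement and quantum chaos}
Suppose that both parts have dimension $d\to\infty$. If $\Psi$ is a random
unit vector, the eigenvalues of $d\,D_\Psi$ follow the Marchenko--Pastur
law
\[
\mu_{\rm MP}=\frac1{2\pi}\sqrt{\frac{4-x}{x}}\,dx,\qquad 0<x<4,
\]
whose moments are the Catalan numbers $\Cat_k=\frac1{k+1}\binom{2k}k$.
This gives Page's law \cite{P}:
\begin{equation}\label{page}
\Ent(\Psi)=\log d-\tfrac12+o(1).
\end{equation}
Bandyopadhyay and Lakshminarayan \cite{BL} found numerically that the
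eigenstates of strongly coupled chaotic maps obey the same two laws. This
is now a standard conjecture of quantum chaos (cf.\ the survey \cite{LZ}).

For non-random systems the rigorous results are much coarser. Keating,
Linden and Wells \cite{KLW} show that a small block of a translation
invariant spin chain is almost maximally entangled in most eigenstates.
Huang \cite{H} bounds the entropy of eigenstates of local Hamiltonians from
above. To our knowledge, neither the Marchenko--Pastur law nor
(\ref{page}) has been proved for the eigenstates of any fixed chaotic
system.

\subsection{Coupled cat maps}
We work in the model of Hannay and Berry \cite{HB}. The classical dynamics
is a matrix $A\in\Sp(2n,\Z)$ acting on a product of $n$ two-dimensional
tori, called sites. The basic many-body example is the chain with
nearest-neighbor coupling (cf.\ \cite{GO}). The quantum spectrum is
degenerate. Following Kurlberg and Rudnick \cite{KR}, one studies the
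\emph{Hecke eigenstates}, which are the joint eigenstates of the map and
its commuting symmetries.

The matrix coefficients of these states were bounded in \cite{GH3, Ke}.
These bounds give the entropy across the middle cut up to $O(1)$. The
constant in (\ref{page}) depends on the whole Schmidt spectrum, and so
needs all of its moments. We compute these moments (Theorem \ref{main}),
and obtain the conjecture for this model.

\subsection{The method}
In general a Hecke eigenstate has no elementary formula, because the Hecke
torus fixes no Lagrangian over $\F_p$. The idea of Gurevich and Hadani
\cite{GH1} is to use a fixed Lagrangian over $\overline\F_p$. In the
corresponding realization the eigenstate is a Kummer sheaf, and only its
Frobenius structure remains complicated. They used this to bound the
values of eigenstates on the two-dimensional torus.

We treat the eigensheaf as a kernel between the two halves of the system,
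and compose it $k$ times, alternately with its adjoint. (Sheaves are
composed in this way in \cite{Ko}.) The problem becomes that of showing
that the result has at most $\Cat_k$ independent endomorphisms. This
question does not involve Frobenius. We move it to characteristic zero,
where it concerns a differential equation of the kind studied by Aomoto
\cite{A}, and answer it by combinatorics on a tree.

\section{The Model}

\subsection{Classical phase space}
Let $V$ be the standard symplectic space of dimension $2n$, with
coordinates $(z,\zeta)$ and form $\omega=z\cdot\zeta'-\zeta\cdot z'$. We
consider it over various fields. Write $V=V_X\oplus V_Y$, where $X$
consists of the first $a$ sites and $Y$ of the others. Unless stated
otherwise, $n=2a$.

Let $A\in\Sp(2n,\Z)$ have $2n$ distinct eigenvalues, generating a number
field $\K$. Choose eigenvectors $f_i^\pm$ ($1\le i\le n$) forming a
symplectic basis, with $\omega(f_i^+,f_i^-)=1$. Write
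\[
f_i^\pm=x_i^\pm+y_i^\pm,\qquad x_i^\pm\in V_X,\quad y_i^\pm\in V_Y.
\]

\begin{definition}\label{general}
The matrix $A$ is in \emph{general position} if:
\begin{enumerate}
\item[\rm(G1)] Any $n$ of the $2n$ vectors $x_i^\pm$ are linearly
independent.
\item[\rm(G2)] The linked pairs form a connected graph on $\{1,\dots,n\}$.
\end{enumerate}
Here $i\ne j$ are \emph{linked} if, for every choice of signs $\eps_m$,
the form $\omega$ is non-degenerate on
$W=\mathrm{span}(x_m^{\eps_m}:m\ne i,j)$ and
\begin{equation}\label{cross}
\frac{[x_i^+,x_j^+]\,[x_i^-,x_j^-]}{[x_i^+,x_j^-]\,[x_i^-,x_j^+]}\ne-1,
\end{equation}
where $[\cdot,\cdot]$ is a determinant on the plane $V_X/W$.
\end{definition}

Condition (G1) says that $V_Y$ is transversal to the span of any $n$
eigenvectors. Taking orthogonal complements, we see that the $y_i^\pm$
satisfy (G1) too. Hence, for $\eps\in\{\pm\}^n$, the Lagrangian
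$L_\eps=\mathrm{span}(f_i^{\eps_i})$ is the graph of an isomorphism
$g_\eps:V_X\to V_Y$, which reverses the sign of $\omega$.

A \emph{word} is a sequence $w=(\eps^1,\dots,\eps^j)$ of sign vectors. Put
\[
g_w=\cdots g_{\eps^3}\,g_{\eps^2}^{-1}\,g_{\eps^1}.
\]
A word of even length is \emph{closed} if $g_w=1$. The $g_\eps$ are
distinct, so two words that differ in exactly one letter cannot both be
closed.

\subsection{Quantization}
Let $p$ be a large prime. We reduce all data modulo a prime of $\K$ above
$p$. Put $\psi(x)=e^{2\pi ix/p}$, and let $\sigma$ be the quadratic
character. The Heisenberg operators act on
$\Hil=\C^{\F_p^n}=\Hil_X\otimes\Hil_Y$ by
\begin{equation}\label{heis}
\pi(z,\zeta)\phi(s)=\psi\big(\zeta\cdot(s-z/2)\big)\,\phi(s-z).
\end{equation}
The Weil representation $\rho$ of $\Sp(2n,\F_p)$ satisfies
$\rho(g)\pi(v)\rho(g)^{-1}=\pi(gv)$, and the quantum map is $\rho(A)$. If
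$g-1$ is invertible, then (cf.\ \cite{GH2})
\begin{equation}\label{weyl}
\rho(g)=\frac{\sigma\big((-1)^n\det(g-1)\big)}{p^n}
\sum_{v}\psi\Big(\tfrac14\,\omega\big(v,\tfrac{g+1}{g-1}v\big)\Big)\pi(v).
\end{equation}

\subsection{Hecke eigenstates}
The centralizer $T$ of $A$ in $\Sp(2n)$ over $\F_p$ is a maximal torus. A
\emph{Hecke eigenstate} is a unit vector on which $T(\F_p)$ acts by a
character $\chi$. Let $F$ be a finite extension of $\F_p$ over which the
$f_i^\pm$ are defined. Over $F$ the torus has coordinates given by
$tf_i^\pm=t_i^{\pm1}f_i^\pm$, and
$\chi(\mathrm{Norm}\,t)=\prod\chi_i(t_i)$ for characters $\chi_i$ of
$F^*$.

\begin{definition}
The eigenstate is \emph{non-resonant of order $K$} if
$\prod\chi_i^{m_i}\ne1$ for every non-zero $m\in\Z^n$ with all
$|m_i|\le K$.
\end{definition}

The characters of $T(\F_p)$ are the $\F_p$-points of the dual torus
\cite[\S5]{DL}, and each relation cuts out a hypersurface of bounded degree
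in it. A character with all $\chi_i^2\neq1$ occurs exactly once in $\Hil$
\cite{Ke}. Hence, of the $p^n$ members of any Hecke basis, all but
$O_{n,K}(p^{n-1})$ are non-resonant of order $K$.

\section{Page's Law}

\begin{theorem}[Moments of the Schmidt spectrum]\label{main}
Let $n=2a$, let $A\in\Sp(2n,\Z)$ be in general position, and let $k\ge1$.
For every sufficiently large prime $p$ and every Hecke eigenstate $\Psi$
that is non-resonant of order $4k$,
\[
p^{-a}\,\Tr\,(p^aD_\Psi)^k=\Cat_k+O_{A,k}(p^{-1/2}).
\]
\end{theorem}

\begin{corollary}[Page's law]\label{cor}
Let $A$ be in general position. Let $p\to\infty$, and let $\Psi_p$ be Hecke
eigenstates that are non-resonant of orders tending to infinity. Then the
empirical distribution of the eigenvalues of $p^aD_{\Psi_p}$ converges to
$\mu_{\rm MP}$, and
\[
\Ent(\Psi_p)=a\log p-\tfrac12+o(1).
\]
\end{corollary}

Let $C$ be the symmetric tridiagonal $n\times n$ matrix with diagonal
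entries $c$ and off-diagonal entries $b$, where $b,c\in\Z$ and $c>2|b|>0$.
The \emph{cat map chain} is the Anosov map
\[
A(z,\zeta)=(z+\zeta+Cz,\ \zeta+Cz).
\]

\begin{theorem}[Page curve of the chain]\label{chain}
For every even $n$ the cat map chain is in general position. Moreover, let
$\Psi_p$ be as in Corollary \ref{cor}, and cut the chain after any site
$a$, $0<a<n$. Then
\[
\Ent(\Psi_p)=\min(a,n-a)\log p-
\begin{cases}\frac12+o(1),&2a=n,\\[2pt] O(1/p),&2a\ne n.\end{cases}
\]
\end{theorem}

\noindent\textbf{Comments.}
\begin{enumerate}
\item \textbf{Physical interpretation.} The chain has local interactions
and no disorder, and nothing is averaged. Each non-resonant eigenstate has,
up to $o(1)$, the entropy of a random vector at every cut.

\item \textbf{The hypothesis on $A$.} General position is a Zariski open
condition, and it is non-empty by Theorem \ref{chain}. So the results hold
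for all $A$ outside a proper subvariety. For two coupled maps, the
condition says that the four vectors $x_i^\pm$ span distinct lines whose
cross-ratio (\ref{cross}) is not $-1$.

\item \textbf{The hypothesis on $\Psi$.} Some eigenstates must be excluded.
When $T$ splits, the state fixed by $\pi(L_\eps)$ is a Hecke eigenstate,
and its Schmidt spectrum is flat. We make no claim about the other resonant
states, about non-Hecke eigenstates, or about composite $1/\hbar$.
\end{enumerate}

Until Section \ref{proofs} we fix $A$, $k$ and $\Psi$ as in Theorem
\ref{main}, and $p$ is large in terms of $A$ and $k$.

\section{Geometrization}

We use $\overline\Q_\ell$-sheaves with Weil structure, and identify
$\overline\Q_\ell$ with $\C$. The trace function of $\G$ is $t_\G$. The
word ``geometrically'' means over $\overline\F_p$. The symbol $\int$
denotes direct image with compact supports. We write $\SL_\psi$ for the
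Artin--Schreier sheaf, and $\SL_\theta$ for a Kummer sheaf extended by
zero.

Recall that the Fourier transform is an equivalence that respects
perversity, purity and duality \cite{KL}. Also, geometrically,
\begin{equation}\label{gauss}
\begin{split}
\int_y\SL_\psi(sy^2)&\simeq\SL_\sigma(s)[-1]\qquad(s\ne0),\\
\int_{s}\SL_\theta(s)\otimes\SL_\psi(sy)&\simeq\SL_{\theta^{-1}}(y)[-1]
\qquad(\theta\ne1).
\end{split}
\end{equation}

\subsection{Two realizations}
\textbf{Rational realization.} A symplectic change of coordinates in $V_X$
and in $V_Y$ separately acts on $\Hil$ by a tensor product of unitary
operators. It does not affect the Schmidt spectrum. After a generic such
change, defined over $\Q$, we may assume that
\begin{equation}\label{transv}
L_\eps\cap\{z=0\}=0,\qquad g_w\{\zeta=0\}\cap\{z=0\}=0,
\end{equation}
for all $\eps$ and all words $w$ of length at most $2k$. The first
intersection is in $V$, and the second is in $V_X$ or $V_Y$.

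\medskip\noindent\textbf{Split realization.} Over $F$, write
$v=\sum(u_if_i^++\xi_if_i^-)$. Formula (\ref{heis}) in the coordinates
$(u,\xi)$ gives a second realization $\pi'$. By (\ref{transv}), $(z,u)$ is
a system of coordinates on $V$. Hence there is a quadratic form $q(z,u)$,
defined over $\K$, with
\begin{equation}\label{gen}
\zeta=\partial_zq,\qquad \xi=-\partial_uq.
\end{equation}
Its mixed Hessian is invertible. Let $\mathcal F$ be the integral transform
with kernel $\psi(q(z,u))$, and denote the corresponding functor by the
same letter. Up to quadratic phases and a linear substitution it is the
Fourier transform.

We have $\pi(v)\mathcal F=\mathcal F\pi'(v)$. In more detail, by
(\ref{gen}) the kernels of the two sides have the same phase:
\begin{equation}\label{inter}
\zeta\cdot(s-z/2)+q(s-z,y)=q(s,y+u)+\xi\cdot(y+u/2).
\end{equation}
This is an identity of polynomials, so the intertwining relation also holds
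for sheaves, in families over $v$.

\subsection{Gaussian integrals}

\begin{lemma}\label{lisse}
Let $\Phi(u,y,b)$ be a quadratic form on $\Aff^N\times\Aff^M\times\Aff^m$
over $F$. Suppose that for every $J\subset\{1,\dots,N\}$ its restriction to
the variables $(u_J,y)$ is non-degenerate. Let $\theta_1,\dots,\theta_N$ be
non-trivial characters. Then
\[
\int_{u,y}\SL_\theta(u)\otimes\SL_\psi(\Phi)
\]
is a lisse sheaf on $\Aff^m$ placed in degree $N+M$. This sheaf has rank
$2^N$ and is pure of weight $N+M$. Its dual is obtained, geometrically, by
inverting $\theta$ and $\psi$.
\end{lemma}

\begin{proof}
Completing the square, we may assume $M=0$. Up to a quadratic phase in $b$,
the integral is a linear pull-back of the Fourier transform of
$\SL_\theta\otimes\SL_\psi(\Phi(u,0))$. The latter sheaf is a middle
extension, since all $\theta_i\ne1$. So, after a shift, its transform is
perverse and pure, with the stated dual.

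The Newton polyhedron at infinity of $\Phi(u,0)$ plus any linear form is
twice the standard simplex. Non-degeneracy along its faces is our
hypothesis. For a non-degenerate polynomial, the twisted cohomology on
$\Gm^N$ lies in degree $N$, and its dimension is $N!$ times the volume of
the polyhedron \cite{F}. Here this is $2^N$.

The transform is therefore a single sheaf of constant rank. By perversity
it has no sections supported on a proper closed subset. So each stalk
embeds in the invariants of the local monodromy, and constancy of the rank
makes that monodromy trivial.
\end{proof}

\subsection{The eigensheaf}
Put $\theta_i=(\chi_i\sigma)^{-1}$. Non-resonance gives
\begin{equation}\label{nonres}
\prod\theta_i^{m_i}\ne1\qquad\text{for }m\ne0,\ |m_i|\le2k.
\end{equation}
Define $\Sh=\mathcal F(\SL_\theta)[n]$. By (\ref{transv}), (\ref{gen}) and
Lemma \ref{lisse}, this is a lisse sheaf on $\Aff^n$ of rank $r=2^n$. It is
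geometrically irreducible, because $\mathcal F$ is an equivalence. So far
it is defined only over $F$. The next statement is the form of the
construction of \cite{GH1} that we need.

\begin{proposition}\label{eigensheaf}
The sheaf $\Sh$ has a Weil structure over $\F_p$, pure of weight $0$, such
that $\Psi$ is proportional to $t_\Sh$.
\end{proposition}

\begin{proof}
The elements $J\in\Sp(2n)$ with $JAJ^{-1}=A^{-1}$ form a $T$-torsor. By
Lang's theorem it has a rational point $J_0$. In the split coordinates,
$J=tJ_0$ is the map $(u_i,\xi_i)\mapsto(-\xi_i/s_i,\,s_iu_i)$, where $s_i$
is a constant times $t_i^{-1}$. Thus $J^2=-1$ and $\det(J-1)=2^n$. By
(\ref{weyl}), the operator
\[
O=\sum_{t\in T(\F_p)}\sum_v\chi(t)^{-1}\,
\psi\big(-\tfrac14\omega(v,tJ_0v)\big)\,\pi(v)
\]
is a non-zero multiple of $\sum_t\chi(t)^{-1}\rho(t)\rho(J_0)$. Its image
is the $\chi$-eigenspace. Choose $z_0$ with $O\delta_{z_0}\ne0$.

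The same formula defines a functor $O$ on complexes over $\F_p$.
Geometrically, (\ref{inter}) gives $O\mathcal F\simeq\mathcal FO'$, where
$O'$ is defined using $\pi'$. The kernel of $O'$ is an external product
over $i$. The $i$-th factor, at a point $(y,y')$, is
\[
\int_{s\ne0}\int_\xi\SL_{\chi_i}(s)\otimes
\SL_\psi\Big(-\frac{s(y-y')^2}4-\frac{\xi^2}{4s}+\frac{\xi(y+y')}2\Big).
\]
By (\ref{gauss}), up to shifts this is
$\int_s\SL_{\chi_i\sigma}(s)\otimes\SL_\psi(syy')\simeq\SL_{\theta_i}(yy')$.
Hence $O'$ takes every complex to $\SL_\theta$ tensored with a constant
complex.

It follows that the complex $O\delta_{z_0}$ is geometrically $\Sh$ tensored
with a constant complex. It is non-zero and defined over $\F_p$, so $\Sh$
is isomorphic to its Frobenius pull-back. Choose a Weil structure on $\Sh$,
and scale it to have weight $0$. By irreducibility, the trace function of
$O\delta_{z_0}$ is a multiple of $t_\Sh$.
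\end{proof}

\subsection{Powers of the eigensheaf}\label{powers}
View $t_\Sh(z_X,z_Y)$ as a $p^a\times p^a$ matrix, and put
$B=p^{-a/2}t_\Sh$. Then
\begin{equation}\label{DB}
D_\Psi=BB^*/\,\Tr\,BB^*.
\end{equation}
Let $B_j=B$ for odd $j$, and $B_j=B^*$ for even $j$. Define matrices
\[
X_0(\zeta_0,z)=\psi(-\zeta_0\cdot z),\qquad X_j=X_{j-1}B_j.
\]
The same recursion, applied to $\Sh$ and its transposed dual, defines
complexes $\X_j$ on $\Aff^a\times\Aff^a$ over $\F_p$ with trace functions
$X_j$. At each step we shift by $[a]$ and multiply Frobenius by
$(-1)^ap^{-a/2}$.

Over $F$, the complex $\X_j$ at $(\zeta_0,z^j)$ is an integral over
$z^0,\dots,z^{j-1}\in\Aff^a$ and $u^1,\dots,u^j\in\Gm^n$. The characters on
the $u^l$ are alternately $\theta$ and $\theta^{-1}$. The phase is
\begin{equation}\label{phase}
-\zeta_0\cdot z^0+\sum_{l=1}^j(-1)^{l-1}q(v_l).
\end{equation}
Here $v_l\in V$ is the vector with $u$-coordinate $u^l$ and $z$-coordinates
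$z^{l-1},z^l$, the one with even index belonging to $X$.

A word $w=(\eps^1,\dots,\eps^j)$ defines the subspace on which $u^l_i=0$
whenever $\eps^l_i=-$. By (\ref{gen}), a point of this subspace is critical
for the restriction of (\ref{phase}) exactly when:
\begin{itemize}
\item $v_l\in L_{\eps^l}$ for all $l$;
\item $v_l$ and $v_{l+1}$ have the same $Y$-component for odd $l$, and the
same $X$-component for even $l$;
\item the $X$-component of $v_1$ has $\zeta$-coordinate $\zeta_0$.
\end{itemize}
So the critical points correspond to the vectors $x_0\in V_X$ with
\begin{equation}\label{bvp}
\zeta(x_0)=\zeta_0,\qquad z(g_wx_0)=z^j.
\end{equation}
By (\ref{transv}) there is exactly one. Hence Lemma \ref{lisse} applies:
\emph{for $j\le2k$, $\X_j$ is a lisse sheaf of rank $r^j$, pure of
weight $0$.}

We can now state the geometric form of Theorem \ref{main}.

\begin{theorem}[Geometric Page law]\label{geom}
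For $j\le k$, the space of geometric endomorphisms of $\X_j$ has dimension
at most $\Cat_j$.
\end{theorem}

The proof occupies the next two sections. The hypotheses for $k$ imply
those for smaller values, so we take $j=k$.

\section{The Differential Equation}

\subsection{Restriction to a line}\label{line}
In this section words have length $2k$. We view a word as a function
$\iota\mapsto w_\iota=\pm1$ on the set of $N=2kn$ indices $\iota=(l,i)$. We
write $w^\iota$ for $w$ with the sign at $\iota$ flipped.

Put $\G=\X_{2k}\otimes\X_0^\vee$. After renaming the variables,
$\int\X_k\otimes\X_k^\vee$ and $\int\G$ are the same integral. Comparing
cohomology in the top degree $4a$, we see that $\dim\End(\X_k)$ is the
dimension of the geometric coinvariants of $\G$. This dimension can only
grow when $\G$ is restricted to a curve.

Identify the base of $\G$ with $V_X$ by $x=(z^{2k},\zeta_0)$. The phase of
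$\G$ is (\ref{phase}) plus $\zeta_0\cdot z^{2k}$. Its critical value for
the word $w$ is a quadratic form in $x$. In the notation of (\ref{bvp}),
the gradient of this form is
\[
\big(\zeta(x_0-g_wx_0),\ z(g_wx_0-x_0)\big).
\]
So the form vanishes identically if and only if $w$ is closed. In that case
$x_0=x$.

Fix $x\in V_X(\Q)$ at which the critical values of all non-closed words are
non-zero. Restrict $\G$ to $\{tx:t\in\Gm\}$, and integrate out
$z^0,\dots,z^{2k-1}$ by completing the square. What remains is a quadratic
form $\Phi(u,t)$ in $N+1$ variables. It is defined over $\K$ and does not
depend on $p$. All principal minors of its $u$-Hessian are non-zero, and
\begin{equation}\label{bound1}
\dim\End(\X_k)\le
\dim H^{N+2}_c\big(\Gm^N\times\Gm,\ \SL_\theta(u)\otimes\SL_\psi(\Phi)\big).
\end{equation}
Here $\theta_{(l,i)}=\theta_i^{(-1)^{l-1}}$.

\subsection{Passage to characteristic zero}

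\begin{lemma}\label{transfer}
There are $\lambda_1,\dots,\lambda_n\in\Q$ with
\begin{equation}\label{nonres0}
\sum m_i\lambda_i\notin\Z\qquad\text{for }m\ne0,\ |m_i|\le2k,
\end{equation}
such that the right side of (\ref{bound1}) equals
$\dim H^N_{\rm dR}(\Gm^N\times\Gm,\ u^\lambda e^{\Phi})$. Here
$\lambda_{(l,i)}=(-1)^{l-1}\lambda_i$, and we use twisted algebraic de Rham
cohomology over $\C$.
\end{lemma}

\begin{proof}
Put $\varphi(u)=\Phi(u,1)$ and $U=\{u\in\Gm^N:\varphi(u)\ne0\}$. We have
$\prod\theta_\iota=1$ and $\sum\lambda_\iota=0$. So on both sides the
substitution $u\mapsto tu$ replaces $\Phi$ by $t^2\varphi(u)$ and changes
nothing else. We express both sides in terms of $U$. We use repeatedly that
$\SL_\theta$ and $u^\lambda$ have no cohomology on $\Gm^N$.

\emph{The $\ell$-adic side.} Add the fiber $t=0$, and push forward along
$s=t^2$. The integrand becomes
$\SL_\theta\otimes\SL_\psi(s\varphi)\otimes(1\oplus\SL_\sigma(s))$. The
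first summand contributes
$H^N_c(\{\varphi=0\},\SL_\theta)=H^{N+1}_c(U,\SL_\theta)$. By
(\ref{gauss}), the second contributes
$H^{N+1}_c(U,\SL_\theta\otimes\SL_\sigma(\varphi))$.

\emph{Specialization.} Away from finitely many primes, $U$ has a smooth
compactification with relative normal crossings boundary. These primes do
not depend on $\theta$. Kummer sheaves of order prime to $p$ lift to
characteristic zero and are tame. So their compactly supported cohomology
is unchanged by specialization \cite[4.7]{K1}. Let $e^{2\pi i\lambda_i}$ be
the monodromy corresponding to $\theta_i$, with the sign of $\lambda$
chosen to suit the duality that follows. Then (\ref{nonres}) gives
(\ref{nonres0}). By Poincar\'e duality and the comparison theorem
\cite{D1}, the $\ell$-adic side has the same dimension as
\begin{equation}\label{two}
H^{N-1}_{\rm dR}(U,u^\lambda)\oplus
H^{N-1}_{\rm dR}(U,u^\lambda\varphi^{-1/2}).
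\end{equation}

\emph{The de Rham side.} Let $R=\C[u^{\pm1}]$. Filter $R[t^{\pm1}]/R[t]$ by
the order of the pole. The graded pieces are acyclic for the
$u$-differential, so we may replace $R[t^{\pm1}]$ by $R[t]$. On $R[t]$ the
operator $\partial_t+2t\varphi$ is injective. The map
\[
t^m\longmapsto\Gamma\big(\tfrac{m+1}2\big)\,(-\varphi)^{-(m+1)/2}
\]
identifies its cokernel with
$R[\varphi^{-1}]/R\ \oplus\ R[\varphi^{-1}]\varphi^{-1/2}$. It carries
$\partial_\iota+t^2\partial_\iota\varphi$ to $\partial_\iota$. So this side
is also equal to (\ref{two}).
\end{proof}

\subsection{The equation}
Let $P_w=(u,1)$ be the critical point of $\Phi(\cdot,1)$ on the subspace of
$w$. Thus $u_\iota(P_w)=0$ if $w_\iota=-1$, and
$\partial_\iota\Phi(P_w)=0$ if $w_\iota=1$. Put
\[
d_w=2\Phi(P_w),\qquad
c(w,\iota)=\begin{cases}\lambda_\iota\,u_\iota(P_w),&w_\iota=1,\\
\partial_\iota\Phi(P_w),&w_\iota=-1.\end{cases}
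\]
By the choice of $x$, we have $d_w=0$ exactly when $w$ is closed.

The polar form of $\Phi$ at the pair $(P_w,P_{w'})$ equals
$d_w+\sum_\iota\partial_\iota\Phi(P_w)\,u_\iota(P_{w'})$. Its symmetry gives
\begin{equation}\label{polar}
d_w-d_{w'}=\sum_{\iota:\ w_\iota\ne w'_\iota}
\frac{w_\iota}{\lambda_\iota}\,c(w,\iota)\,c(w',\iota).
\end{equation}
If $w$ is closed, then $w^\iota$ is not. Taking $w'=w^\iota$, we get
$c(w,\iota)\ne0$ and
\begin{equation}\label{ratio}
\frac{c(w^\iota,\iota)}{d_{w^\iota}}=-\frac{w_\iota\lambda_\iota}{c(w,\iota)}.
\end{equation}
Finally, for a function $S$ on words put
\[
(ES)(w)=\sum_\iota c(w^\iota,\iota)\,S(w^\iota).
\]

\begin{lemma}\label{ode}
The space $H^N_{\rm dR}(\Gm^N\times\Gm,u^\lambda e^\Phi)$ is the space of
Laurent polynomial solutions of
\begin{equation}\label{eq}
\partial_ts(t,w)+t\,d_w\,s(t,w)+(Es)(t,w)=0.
\end{equation}
\end{lemma}

\begin{proof}
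Let $b_w=u^\lambda\prod_{w_\iota=-1}u_\iota^{-1}$. Since
$\lambda_\iota\notin\Z$, the elements
\[
\prod_{w_\iota=1}u_\iota^{m_\iota}\prod_{w_\iota=-1}
\partial_\iota^{m_\iota}\cdot b_w\qquad(m_\iota\ge0)
\]
form a basis of $Ru^\lambda$. Filter by $\sum m_\iota$. The associated
graded module is a sum of polynomial rings, one for each $w$. On each of
them the commuting operators
$\nabla_\iota=\partial_\iota+\partial_\iota\Phi$ act by $N$ linear forms.
These forms are independent, because the principal minors are non-zero.

Hence $Ru^\lambda[t^{\pm1}]$ is free over
$\C[t^{\pm1}][\nabla_1,\dots,\nabla_N]$, with basis $b_w$. The relative de
Rham cohomology therefore lies in degree $N$ and has basis $[b_w]$. The
space we want is the kernel of the Gauss--Manin connection on it.

The symmetry of the polar form at $P_w$ and $(u,t)$ reads
\[
\partial_t\Phi=d_wt+\sum_{w_\iota=-1}\partial_\iota\Phi(P_w)\,u_\iota
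-\sum_{w_\iota=1}u_\iota(P_w)\,\partial_\iota\Phi.
\]
In the first sum $u_\iota b_w=b_{w^\iota}$. In the second,
$[\partial_\iota\Phi\cdot b_w]=-\lambda_\iota[b_{w^\iota}]$. So the
connection takes $[b_w]$ to $d_wt[b_w]+\sum_\iota c(w,\iota)[b_{w^\iota}]$,
which gives (\ref{eq}).
\end{proof}

\subsection{The solutions are constant}

\begin{lemma}\label{cancel}
Let $S$ be supported on closed words, and let $w$ be closed. Let $I$ be a
set of indices that contains both or neither of $\iota,\iota'$ whenever
$S(w^{\iota\iota'})\ne0$. Then
\[
\sum_{\iota\in I}\frac{w_\iota\lambda_\iota}{c(w,\iota)}\,(ES)(w^\iota)
=S(w)\sum_{\iota\in I}w_\iota\lambda_\iota.
\]
\end{lemma}

\begin{proof}
Expand $ES$. The terms containing $S(w)$ give the right side. Let
$w'=w^{\iota\iota'}$ be closed, with $\iota\ne\iota'$ in $I$. The
coefficient of $S(w')$ is
\[
w_\iota\lambda_\iota\frac{c(w',\iota')}{c(w,\iota)}
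+w_{\iota'}\lambda_{\iota'}\frac{c(w',\iota)}{c(w,\iota')}.
\]
By (\ref{polar}) this is a multiple of $d_w-d_{w'}=0$.
\end{proof}

Let $\mathcal E$ be the space of functions $S$ supported on closed words
and satisfying $ES=0$.

\begin{proposition}\label{const}
We have $\dim\End(\X_k)\le\dim\mathcal E$.
\end{proposition}

\begin{proof}
Let $s\ne0$ be a Laurent polynomial solution of (\ref{eq}). Its lowest term
shows that $s$ is a polynomial. Write $s=t^mS+t^{m-1}S_1+\cdots$ with
$S\ne0$.

The coefficient of $t^{m+1}$ in (\ref{eq}) shows that $S$ is supported on
closed words. The coefficient of $t^m$ gives $d_{w'}S_1(w')=-(ES)(w')$ for
all $w'$. At a closed word $w$, the coefficient of $t^{m-1}$ gives
$mS(w)=-(ES_1)(w)$. Using (\ref{ratio}), and Lemma \ref{cancel} for the set
of all indices, we obtain
\[
mS(w)=\sum_\iota\frac{c(w^\iota,\iota)}{d_{w^\iota}}(ES)(w^\iota)
=-S(w)\sum_\iota w_\iota\lambda_\iota.
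\]
By (\ref{nonres0}), the last sum is either zero or not an integer. Hence
$m=0$, and $s=S\in\mathcal E$. Now apply (\ref{bound1}) and Lemmas
\ref{transfer} and \ref{ode}.
\end{proof}

\section{Walks on the Tree}

It remains to show that $\dim\mathcal E\le\Cat_k$. A word can be closed
because its letters cancel formally. It can also be closed because the
matrices $g_\eps$ satisfy a relation. We first show that words of the
second kind do not contribute. Then we count the contribution of the
others.

\subsection{Lines and transvections}
Let $\mathcal T$ be the $r$-regular tree, with the edges at each vertex
labeled bijectively by $\{\pm\}^n$. Its vertices have types $X$ and $Y$
alternately. Fix a root $o$ of type $X$. A word is then a walk from $o$.

Let $\Gamma$ be the group of automorphisms that preserve labels and types.
It acts simply transitively on the $X$-vertices. For a word of even length,
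let $\gamma_w\in\Gamma$ take $o$ to the end of $w$.

A \emph{section} assigns to each edge $e$ with label $\eps$ a vector
$v_e\in L_\eps$. We require that the edges at an $X$-vertex have the same
$X$-component, and likewise for $Y$. The component at any $X$-vertex
identifies the space $\mathcal V$ of sections with $V_X$. The group
$\Gamma$ acts on $\mathcal V$ symplectically, and $w$ is closed exactly
when $\gamma_w$ acts trivially.

An \emph{$i$-line} is a bi-infinite path whose labels alternate between two
sign vectors that differ only at $i$. Each edge lies on one $i$-line for
each $i$. We orient an $i$-line $\Lambda$ so that its edges with $\eps_i=+$
go from $X$ to $Y$. Let $\gamma_\Lambda\in\Gamma$ be the translation by two
steps along $\Lambda$.

The element $\gamma_\Lambda$ acts non-trivially on $\mathcal V$. It fixes
the hyperplane of sections for which the $f_i^{\eps_i}$-coordinate of $v_e$
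vanishes, where $e$ is any edge of $\Lambda$. So it acts as a transvection.

Flipping has a simple description. Suppose that the $l$-th step of $w$ lies
on the $i$-line $\Lambda$. Then $w^{(l,i)}$ takes this step in the opposite
direction along $\Lambda$, and the rest of the walk is moved by
$\gamma_\Lambda^{\mp1}$. Moreover, for $\iota=(l,i)$,
\begin{equation}\label{sign}
w_\iota\lambda_\iota=\pm\lambda_i.
\end{equation}
In both places the upper sign applies when the step follows the
orientation.

\begin{lemma}\label{sep}
Consider transvections up to inversion.
\begin{enumerate}
\item[\rm(a)] Distinct $i$-lines through a vertex have distinct
transvections.
\item[\rm(b)] If $i,j$ are linked, the $j$-lines through the different
edges of an $i$-line have distinct transvections.
\item[\rm(c)] No transvection has a finite orbit under conjugation by each
of the $n$ transvections of the lines through a given edge.
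\end{enumerate}
\end{lemma}

\begin{proof}
At an $X$-vertex, the $i$-line through the edge $\eps$ has fixed hyperplane
$\mathrm{span}(x_m^{\eps_m}:m\ne i)$. The same holds with $y$ at a
$Y$-vertex. So (a) follows from (G1). The direction of a transvection as in
(c) would lie in all $n$ hyperplanes of the edge, and their intersection is
zero.

For (b), rename the signs so that one edge of the $i$-line has label
$(-,\dots,-)$. Write $x_m^+=\sum_lP_{lm}x_l^-$ and $\Omega=P-P^t$. In the
bases $x^-$ and $y^-$, the vector $(u,\xi)$ has components $\xi+Pu$ and
$\xi+P^tu$. The Gram matrix of the basis $x^-$ is $-\Omega^{-1}$. So the
non-degeneracy of $W$ means that $\Omega_{ij}\ne0$.

The cross-ratio (\ref{cross}) is $\delta/(P_{ii}P_{jj})$, where
$\delta=P_{ii}P_{jj}-P_{ij}P_{ji}$. It is not $1$, by (G1). Thus
$\delta\ne\pm P_{ii}P_{jj}$.

For the label with plus signs on a set $J$ we have
$g_Jx=x-\Omega_{\cdot J}P_{JJ}^{-1}x_J$. The transvection of our $i$-line
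is $g_i$. Those of the crossing $j$-lines are the conjugates of $g_j$ and
of $g_i^{-1}g_{ij}$ by the powers of $g_i$. We compute
\[
\Tr\,(g_i-1)(g_j-1)=-\frac{\Omega_{ij}^2}{P_{ii}P_{jj}},\qquad
\Tr\,(g_i-1)(g_i^{-1}g_{ij}-1)=-\frac{\Omega_{ij}^2}{\delta}.
\]
These traces differ even up to sign, so the two families are disjoint. Both
traces are non-zero, so no non-trivial power of $g_i$ fixes the direction
of a member. Hence the members of each family are distinct.
\end{proof}

\subsection{Relations do not contribute}

\begin{proposition}\label{free}
Every $S\in\mathcal E$ is supported on walks that return to $o$.
\end{proposition}

\begin{proof}
Let $\Delta$ be the normal subgroup of $\Gamma$ generated by the $\gamma_w$,
for $w$ in the support of some element of $\mathcal E$. It acts trivially
on $\mathcal V$. We must show that $\Delta=1$.

The \emph{class} of a line $\Lambda$ is the image of
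$\{\gamma_\Lambda^{\pm1}\}$ in $\Gamma/\Delta$. It determines the
transvection up to inversion, so Lemma \ref{sep} applies to classes. The
group $\Gamma/\Delta$ acts on classes by conjugation.

For each $i$ we define a function $h_i$ from the vertices to the free
abelian group on the classes. (It is a variant of Fox's free derivative.)
Put $h_i(o)=0$, and let each positively oriented step along an $i$-line add
the class of that line. Then
\begin{equation}\label{cocycle}
h_i(\gamma y)=\gamma\,h_i(y)+h_i(\gamma o),\qquad\gamma\in\Gamma.
\end{equation}
We will show that $h_1$ is $\Delta$-invariant and injective.

\medskip\noindent\textbf{Step 1. Each $h_i$ is $\Delta$-invariant.}
Let $S\in\mathcal E$ and $S(w)\ne0$. Fix a class. Let $I$ be the set of
$(l,i)$ such that the $i$-line through the $l$-th step of $w$ has this
class.

Suppose $S(w^{\iota\iota'})\ne0$ with $\iota\ne\iota'$. Both words are
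closed, so the two flips occur at different steps. Let $\Lambda$ and
$\Lambda'$ be the lines of the earlier and the later flip. The end of the
walk is moved by $\gamma_\Lambda^{\pm1}\gamma_{\Lambda'}^{\pm1}$, and this
element must lie in $\Delta$. So the two lines have the same class.

Thus Lemma \ref{cancel} applies to $I$, and
$\sum_{\iota\in I}w_\iota\lambda_\iota=0$. By (\ref{sign}) this sum is
$\sum m_i\lambda_i$, where $m_i$ is the coefficient of our class in
$h_i(\gamma_wo)$. By (\ref{nonres0}) all $m_i$ vanish. Hence
$h_i(\gamma_wo)=0$.

By (\ref{cocycle}), the map $\gamma\mapsto h_i(\gamma o)$ is a
$\Gamma$-equivariant homomorphism on $\Delta$. So it vanishes on $\Delta$,
which proves the claim. In particular, (\ref{cocycle}) depends only on the
image of $\gamma$ in $\Gamma/\Delta$.

\medskip
The \emph{$i$-levels} of an oriented edge are the coefficients of the class
of its $i$-line in $h_i$, at its first and second endpoints. They are
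consecutive integers, and they vary monotonically along the line. Say that
two oriented edges \emph{agree at $i$} if they have the same $i$-class and
the same $i$-levels.

\medskip\noindent\textbf{Step 2. If $i,j$ are linked, agreement at $i$
implies agreement at $j$.}
Let $\Lambda,\Lambda'$ be $i$-lines of the same class. Number their vertices
$y_m,y_m'$ so that the shift by two is the same element
$\gamma\in\Gamma/\Delta$ on both. Let $e_m=(y_m,y_{m+1})$ and
$\alpha_m=h_j(y_{m+1})-h_j(y_m)$, and define $e'_m,\alpha'_m$ likewise. Each
$\alpha_m$ is a signed class, and $\alpha_{m+2}=\gamma\alpha_m$. By
(\ref{cocycle}), for any $m$ and $s$,
\begin{equation}\label{period}
(\gamma-1)\big(h_j(y_m)-h_j(y'_s)\big)
=\alpha_m+\alpha_{m+1}-\alpha'_s-\alpha'_{s+1}.
\end{equation}

Let $\mathcal O$ be the $\gamma$-orbit of the class of $\alpha_m$. By Lemma
\ref{sep}(b), it is infinite and does not contain the class of
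$\alpha_{m+1}$. It also contains at most one of the classes of $\alpha'_s$
and $\alpha'_{s+1}$. The coefficients of the left side of (\ref{period})
sum to zero over $\mathcal O$. Hence $\alpha'_s=\alpha_m$ for some
$s=s(m)$. By (b) again, $e'_{s(m)}$ is the only edge of $\Lambda'$ with the
$j$-class of $e_m$.

For this $s$, the right side of (\ref{period}) vanishes on $\mathcal O$. So
$h_j(y_m)-h_j(y'_s)$ is constant on $\mathcal O$. It has finite support, so
it is zero there. We have shown that $e_m$ and $e'_{s(m)}$ agree at $j$.

Now apply this to the $j$-lines through these two edges, with $i$ and $j$
exchanged. The two edges have the same $i$-class, so they have the same
$i$-levels, up to order. Levels are monotone, and $s(m+2)=s(m)+2$. Hence
$s(m)=m+s(0)$, and $y_m$ and $y'_{s(m)}$ have the same level for all $m$.

So the pairs of oriented edges of $\Lambda$ and $\Lambda'$ that agree at
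$i$ are exactly the pairs $(e_m,e'_{m+s(0)})$ and their reverses. They all
agree at $j$.

\medskip\noindent\textbf{Step 3. If edges $e,e'$ with origins $y,y'$ agree
at $1$, then $h_1(y)=h_1(y')$.}
By Step 2 and (G2), edges that agree at one index agree at all of them. Fix
$i$, and number the $i$-lines through $e$ and $e'$ as in Step 2, with
$e=e_0$. By the description just given, we may also assume $e'=e'_0$. Then
$e_m$ and $e'_m$ agree at $i$, and hence at $1$, for all $m$.

Formula (\ref{period}) holds for every $j$. With $j=1$, it shows that
$h_1(y)-h_1(y')$ is fixed by the translation along the $i$-line through
$e$. This holds for each $i$, so Lemma \ref{sep}(c) gives $h_1(y)=h_1(y')$.

\medskip\noindent\textbf{Step 4. The function $h_1$ is injective.}
Otherwise, take a shortest non-trivial geodesic $y_0,\dots,y_l$ with
$h_1(y_0)=h_1(y_l)$. Its first edge changes the coefficient of some class
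by $\pm1$. A later edge must cross the same two levels of that class in the
opposite direction. So for some $m\ge1$ the edges $(y_1,y_0)$ and
$(y_m,y_{m+1})$ agree at $1$.

By Step 3 we have $h_1(y_1)=h_1(y_m)$, so $m=1$ by minimality. By Lemma
\ref{sep}(a), the two edges then lie on one line. This contradicts the
monotonicity of levels.
\end{proof}

\subsection{Folding}
Fix two sign vectors that differ in one place. Call a walk \emph{standard}
if it returns to $o$ and stays on the ray from $o$ along which these two
labels alternate, in a fixed order. There are $\Cat_k$ standard walks of
length $2k$.

\begin{proposition}\label{fold}
The support of every non-zero $S\in\mathcal E$ contains a standard walk.
\end{proposition}

\begin{proof}
Let $S(w)\ne0$, and let $\Lambda$ be an $i$-line on which $w$ makes $2m$
steps. Flipping subsets of these steps gives a family of walks, indexed by
$\{\pm\}^{2m}$. A member is determined by its \emph{height function}, the
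sequence of partial sums of the directions of these steps. The height
measures the position along $\Lambda$, starting from the vertex of
$\Lambda$ nearest to $o$. By Proposition \ref{free}, $S$ restricts to a
vector of weight zero in the $\mathfrak{sl}_2$-module
$(\C^2)^{\otimes2m}$.

\medskip\noindent\textbf{Step 1. After a diagonal rescaling, this vector is
invariant.}
For a closed word, the critical point is given by the section $v$ with
component $x$ at $o$ (Section \ref{line}). The coordinate $u_i(v_e)$ has
the same value $\alpha$ on all edges of $\Lambda$ with $\eps_i=+$. This is
because a transvection preserves the linear form that cuts out its fixed
hyperplane. Likewise $\xi_i(v_e)$ has the same value $\beta$ on the other
edges.

So, if the $l$-th step of a closed word goes positively along $\Lambda$,
its coefficient $c$ at $(l,i)$ is a non-zero number $c_l$ that depends only
on $l$. In more detail, $c_l=\lambda_i\alpha$ for odd $l$, and $c_l=\beta$
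for even $l$.

Let $w'$ be a member of the family of weight $-2$. A line is determined by
its translation in $\Gamma$. Hence a flip that makes $w'$ return to $o$
must reverse a negative step on $\Lambda$. The equation $(ES)(w')=0$
becomes
\[
\sum_lc_l\,S\big((w')^{(l,i)}\big)=0,
\]
where $l$ runs over these negative steps. Multiply the value of $S$ on each
member by the product of the $c_l$ over its positive steps. The resulting
vector is killed by the lowering operator, so it is invariant.

\medskip\noindent\textbf{Step 2. Straightening.}
The invariants are spanned by the tensors
\[
\tau_P=\bigotimes_{\text{pairs of }P}(e_+\otimes e_--e_-\otimes e_+),
\]
where $P$ runs over the non-crossing pairings of the $2m$ steps \cite{RTW}.
Let $H_P\ge0$ be the height function that counts the open pairs of $P$. The
tensor $\tau_P$ is non-zero at $\pm H_P$. It vanishes at a height function
$H$ unless $|H|\le H_P$.

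Let $H$ be the height function of $w$. Some $P$ with $H_P\ge|H|$ occurs in
the expansion of our vector. Take one with $H_P$ maximal. Then both members
with heights $\pm H_P$ lie in the support of $S$.

Replacing $H$ by $\pm H_P$ does not decrease the distance from $o$ at any
time. It increases the distance wherever $H_P>|H|$. Let $\Sigma$ be the set
of walks in the support for which the sum of these distances is maximal.
For $w\in\Sigma$ we must have $H_P=|H|$. So $\Sigma$ is stable under
\emph{folding}, that is, under replacing $H$ by $|H|$ or by $-|H|$, along
any line.

\medskip\noindent\textbf{Step 3. Folding onto the ray.}
The \emph{depth} of an edge is the distance from $o$ to its farther end.
Suppose that all edges of $w\in\Sigma$ of depth less than $d$ lie on the
standard ray. Then all its edges of depth $d$ leave from one vertex $y$.

Their labels lie in the cube $\{\pm\}^n$, with the label of the edge from
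$y$ towards $o$ removed (nothing is removed if $d=1$). This graph is
connected, since $n\ge2$. Let $\eps,\eps'$ be adjacent in it. Folding along
the line through $y$ with these labels replaces $\eps$ by $\eps'$ at depth
$d$. It changes no other edge of depth at most $d$.

Repeatedly move a label that is farthest from the standard one a step
closer to it. After finitely many foldings, all edges of depth $d$ lie on
the ray. Induction on $d$ gives a standard walk in $\Sigma$.
\end{proof}

\noindent\textbf{Summary.} Restriction to standard walks is injective on
$\mathcal E$. Hence $\dim\mathcal E\le\Cat_k$, and Theorem \ref{geom}
follows from Proposition \ref{const}.

\section{Proof of Page's Law}\label{proofs}

\subsection{The moments}
Theorem \ref{geom} bounds a dimension, and says nothing about Frobenius. We
obtain the asymptotics by the argument that identifies the principal graph
$A_\infty$ in subfactor theory (cf.\ \cite{J}).

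For functions on $\F_p^{2a}$ put
$\langle\phi,\phi'\rangle=p^{-2a}\sum\phi\,\overline{\phi'}$. The Betti
numbers of $\X_j\otimes\X_l^\vee$ for $j,l\le k$ are those of exponential
sums of bounded degree in boundedly many variables. They are therefore
bounded in terms of $n$ and $k$ \cite{K2}.

Let $\J,\J'$ be geometrically irreducible direct summands, over $\F_p$, of
the sheaves $\X_j$. Deligne's theorem \cite{D2} gives
\begin{equation}\label{orth}
\langle t_\J,t_{\J}\rangle=1+O(p^{-1/2}),\qquad
\langle t_\J,t_{\J'}\rangle=O(p^{-1/2}),
\end{equation}
where the second estimate assumes that $\J$ and $\J'$ are geometrically
non-isomorphic. More generally, it holds for any summand $\J'$ that does
not contain $\J$ geometrically. All these sheaves are geometrically
semisimple, by purity.

\medskip\noindent\textbf{Proof of Theorem \ref{main}.}
Let $\beta(j,l)$ be the number of walks of length $j$ from $0$ to $l$ on
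$\Z_{\ge0}$. Then $\sum_l\beta(j,l)^2=\Cat_j$. Define $r_{-1}=0$, $r_0=1$
and $r_{l+1}=r\,r_l-r_{l-1}$. These numbers increase strictly, and
$r^j=\sum_l\beta(j,l)\,r_l$.

For a summand $\J$ of $\X_j$, let $\J^+$ be the summand of $\X_{j+1}$
obtained by one more composition. Its trace function is $t_\J B_{j+1}$. We
construct geometrically irreducible summands $\J_j\subset\X_j$ over $\F_p$,
of rank $r_j$, for $j\le k$. For $j<k$ they will satisfy
\begin{equation}\label{rec}
\begin{split}
\J_j^+&\simeq\J_{j+1}\oplus\J_{j-1}\quad\text{geometrically},\\
t_{\J_j}B_{j+1}&=t_{\J_{j+1}}+\big(1+O(p^{-1/2})\big)\,t_{\J_{j-1}}.
\end{split}
\end{equation}

Start with $\J_{-1}=0$ and $\J_0=\X_0$. Suppose that $\J_j$ has been
constructed and that $j<k$. For $j\ge1$ we have $B_{j+1}^*=B_j$, so
\begin{equation}\label{adj}
\langle t_{\J_j}B_{j+1},t_{\J_{j-1}}\rangle
=\langle t_{\J_j},t_{\J_{j-1}}B_j\rangle=1+O(p^{-1/2}).
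\end{equation}
Hence $\J_j^+\simeq\J'\oplus\J_{j-1}$ geometrically, for some $\J'$. It
follows that, geometrically,
\[
\X_{j+1}\simeq\J'\oplus\bigoplus_{l<j}\J_l^{\,\oplus\beta(j+1,l)}.
\]
Comparing ranks, $\J'$ has rank $r_{j+1}>0$. Also,
\[
\dim\End(\X_{j+1})\ge\dim\End(\J')+\Cat_{j+1}-1.
\]
By Theorem \ref{geom}, $\J'$ is irreducible.

The ranks of $\J'$ and $\J_{j-1}$ differ, so Frobenius preserves both
summands of $\J_j^+$. On the second it differs from the given Frobenius by
a scalar. This scalar is $1+O(p^{-1/2})$, by (\ref{orth}) and (\ref{adj}).
Put $\J_{j+1}=\J'$. This completes the induction.

Iterating (\ref{rec}) gives
$X_j=\sum_l\big(\beta(j,l)+O(p^{-1/2})\big)t_{\J_l}$. The matrix
$p^{-a/2}X_0$ is unitary, so (\ref{orth}) yields
\[
p^{-a}\,\Tr\,(BB^*)^j=\langle X_j,X_j\rangle=\Cat_j+O(p^{-1/2}),
\qquad j\le k.
\]
Substitute the cases $j=1$ and $j=k$ in (\ref{DB}). \qed

\medskip\noindent\textbf{Proof of Corollary \ref{cor}.}
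The measure $\mu_{\rm MP}$ is determined by its moments, so the empirical
measures $\mu_p$ converge to it. We have
\[
\Ent(\Psi_p)=a\log p-\int x\log x\,d\mu_p.
\]
The second moments are bounded, so $x\log x$ is uniformly integrable. The
limit of the integral is the derivative at $s=1$ of
\[
\int x^s\,d\mu_{\rm MP}=\frac{\Gamma(2s+1)}{\Gamma(s+1)\Gamma(s+2)}.
\]
This derivative is $\frac12$. \qed

\subsection{The chain}
\noindent\textbf{Proof of Theorem \ref{chain}.}
We return to the original coordinates. The matrix $C$ has distinct positive
eigenvalues $c_i$, with eigenvectors
$\kappa_i(m)=\sin\frac{\pi im}{n+1}$. For each root $\mu$ of
$\mu+\mu^{-1}=2+c_i$, the vector
\[
f(\mu)=\big(\kappa_i,\ (1-\mu^{-1})\kappa_i\big)
\]
is an eigenvector of $A$ with eigenvalue $\mu$. These $2n$ eigenvalues are
positive and distinct.

\medskip\noindent\textbf{Condition (G1).}
By the three-term recurrence, $\kappa_i(m)/\kappa_i(1)$ is a polynomial of
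degree $m-1$ in $\mu+\mu^{-1}$. So, in suitable linear coordinates on
$V_X$, the component $x(\mu)$ is proportional to
$(\mu^{-a},\dots,\mu^{a-1})$. By Vandermonde's determinant, any $2a$ of
these vectors are independent. This holds for every cut. By symmetry, any
$2(n-a)$ of the vectors $y(\mu)$ are independent.

\medskip\noindent\textbf{Condition (G2).}
Let $n=2a$. Projecting a rational normal curve from $n-2$ of its points
preserves cross-ratios. So the left side of (\ref{cross}) is
$(\mu_i-\mu_j)^2/(\mu_i\mu_j-1)^2$, which is positive.

We have $\kappa_i(a+1)=s_i\kappa_i(a)\ne0$, where $s_i=(-1)^{i+1}$. Let
$\mu,\mu'$ belong to different indices $l,m$. The Christoffel--Darboux
formula gives
\[
\omega\big(x(\mu),x(\mu')\big)
=b\,\kappa_l(a)\kappa_m(a)\,\frac{s_l-s_m}{1-\mu\mu'}.
\]
Let $i,j$ have opposite parity. The remaining indices are then equally
divided between the two parities. Up to a non-zero factor, the Gram
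determinant of $W$ is the square of a Cauchy determinant, so it is
non-zero. Hence $i$ and $j$ are linked, and (G2) holds. Corollary \ref{cor}
now gives the entropy at the middle cut.

\medskip\noindent\textbf{The other cuts.}
By symmetry, let $2a<n$. Here the bound for matrix coefficients of
\cite{GH3, Ke} suffices, and we recall its proof. Decompose $V$ over $\F_p$
into minimal $T$-stable symplectic subspaces. The torus and the eigenstate
$\Psi$ factor accordingly.

Consider a factor of dimension $2d$. On it, $t-1$ is invertible for every
rational $t\ne1$. So for $v\ne0$, formula (\ref{weyl}) expresses
$\langle\pi(v)\Psi,\Psi\rangle$ as a character sum over $t\ne1$, divided by
the order of the torus. Geometrically, the summand is an external product
of $d$ non-trivial sheaves of rank one on $\Gm\setminus\{1\}$, each with
$\dim H^1_c\le2$. The matrix coefficient is therefore $O(p^{-d/2})$.

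Let $V_s$ be a sum of such subspaces, of dimension $2s>0$. If $v\in V_s$
has a non-zero component in each of them, then
$|\langle\pi(v)\Psi,\Psi\rangle|^2=O(p^{-s})$. The independence of the
$y(\mu)$ gives
\[
\dim(V_X\cap V_s)=\max\big(0,\,2s-2(n-a)\big)\le s-1.
\]
Hence
\[
p^a\,\Tr\,D_\Psi^2=\sum_{v\in V_X(\F_p)}|\langle\pi(v)\Psi,\Psi\rangle|^2
=1+O(1/p).
\]
Since $-\log\Tr\,D_\Psi^2\le\Ent(\Psi)\le a\log p$, the theorem follows.
\qed

\end{document}
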